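\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{\bf Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\En}{\mathbf{E}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dv}{div}

\begin{document}
\setlength\parskip{5pt}

\title[Existence of branched stable minimal hypersurfaces]{Existence of branched stable minimal hypersurfaces: manifolds with non-trivial fundamental group and the two-valued Dirichlet problem}
\author{Claude}
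\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a minimisation problem whose solutions are stable minimal hypersurfaces that may cross themselves and branch, but have no triple junctions. In any smooth Riemannian manifold of dimension $n+1$, the minimisers are smoothly immersed away from a closed set of dimension at most $n-2$, and are two-valued $C^{1,\alpha}$ graphs near their branch points. We deduce that every closed Riemannian manifold that is not simply connected contains a closed stable minimal hypersurface of this kind, possibly one-sided, which meets every non-contractible loop. We also solve the Dirichlet problem for two-valued $C^{1,1/2}$ minimal graphs over strictly convex domains, in every dimension and for arbitrary continuous boundary values.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An area minimising hypersurface has no branch points, but a stable minimal hypersurface may have them. The simplest have multiplicity two and are modelled on the two-valued graph of $\operatorname{Re}z^{3/2}$. Their local theory is well developed. By \cite{MW}, which builds on \cite{Wic14}, a stable codimension 1 integral $n$-varifold without triple junctions is a two-valued $C^{1,\alpha}$ graph near a branch point of density 2. The branch set of such a graph has dimension at most $n-2$ (\cite{SW16}), and Krummel and Wickramasekera \cite{KW} proved that it is countably $(n-2)$-rectifiable, with a unique tangent function at almost every point. The dimension bound has recently been extended to higher multiplicity in \cite{KMW}.

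Much less is known about where such hypersurfaces come from. For $n\geq3$, the examples in \cite{SW07}, \cite{Kru19} and \cite{FMM} rely on symmetry, which fixes the branch set in advance. As explained in \cite{FMM}, the general problem is delicate because the branch set is a free boundary of codimension two, and its location has to be found. The usual minimisation problems do not help. Minimising integral or mod 2 hypersurfaces do not branch, and minimising hypersurfaces mod $p$ have no branch points of immersed type (\cite{MS}).

A related global question is which closed Riemannian manifolds $N$ contain a closed \emph{stable} minimal hypersurface. For closed geodesics it is enough that $\pi_1(N)\neq1$. For hypersurfaces, minimisation in homology requires a finite cover of $N$ with non-zero $H^1(\,\cdot\,;\mathbb{Z}_2)$. It gives nothing if, for instance, $\pi_1(N)$ has odd order or has no non-trivial finite quotient. One can always minimise the boundary area of a fundamental domain (\cite{Cho}, \cite{CN}), but the result is a soap film, which in general has triple junctions along a set of dimension $n-1$.

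Here we treat both questions by means of a single variational problem. We partition the ambient space into cells and colour each cell black or white. An interface is counted once if it separates cells of opposite colours, and twice if it separates different cells of the same colour. This rule excludes triple junctions while retaining crossings and branch points.

\subsection{Main results of the present work} Throughout, $n\geq2$.

\noindent\textbf{Theorem A.} \emph{Let $N$ be a closed, connected, smooth Riemannian manifold of dimension $n+1$ with $\pi_1(N)\neq1$. There is a non-zero stationary integral $n$-varifold in $N$, with multiplicity at most $2$ and non-negative second variation, whose support $M$ has the following properties.}
\begin{enumerate}
\item[(a)] \emph{Outside a closed set of Hausdorff dimension at most $n-2$, $M$ is a smoothly immersed minimal hypersurface whose only self-intersections are transverse double points. This immersion is stable with respect to all compactly supported sections of its normal bundle.}
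\item[(b)] \emph{$M$ meets every non-contractible loop in $N$.}
\item[(c)] \emph{If $n=2$, then $M$ is the image of a closed surface under a branched minimal immersion, and every branch point has multiplicity $2$.}
\end{enumerate}

The hypothesis on $\pi_1(N)$ cannot be dropped, since the round sphere carries no stable stationary $n$-varifold (\cite{LS}). Nor can one ask for $M$ to be two-sided, as round lens spaces show. To our knowledge, the existence of a hypersurface satisfying both (a) and (b) was not known in general even when $H^1(N;\mathbb{Z})\neq0$.

The second result is a general existence theorem for the codimension 1 graphs studied in \cite{SW16} and \cite{KW}.

\noindent\textbf{Theorem B.} \emph{Let $\Omega\subset\R^n$ be a bounded, strictly convex domain and let $\phi^-\leq\phi^+$ be continuous functions on $\partial\Omega$. There are continuous functions $u^-\leq u^+$ on $\overline\Omega$, equal to $\phi^-,\phi^+$ on $\partial\Omega$, such that:}
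\begin{enumerate}
\item[(a)] \emph{the two-valued function $u=\{u^-,u^+\}$ is locally $C^{1,1/2}$ in $\Omega$, and its graph is stationary and stable in $\Omega\times\R$;}
\item[(b)] \emph{each component of $\{u^-<u^+\}\subset\overline\Omega$ contains exactly one component of $\{\phi^-<\phi^+\}\subset\partial\Omega$.}
\end{enumerate}

Conclusion (b) says that the two sheets remain joined in the interior in the pattern prescribed on the boundary. It rules out the trivial solution, in which the two sheets are found separately, whenever $\{\phi^-<\phi^+\}$ is disconnected. It can also force branch points; see Remark~\ref{branch}. No symmetry or smallness is assumed.

Both theorems rest on the following regularity result. The precise definitions are in Section~\ref{prelim}.

\noindent\textbf{Theorem C.} \emph{Let $f$ be a minimising coloured partition of a smooth Riemannian manifold of dimension $n+1$, and let $V$ be the associated varifold. Then $\spt\|V\|$ is a disjoint union $\mathcal R\cup\mathcal T\cup\mathcal B\cup\mathcal S$, where:}
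\begin{enumerate}
\item[(a)] \emph{near a point of $\mathcal R$, $V$ is a smooth embedded minimal hypersurface with multiplicity $1$ or $2$;}
\item[(b)] \emph{near a point of $\mathcal T$, $V$ is the sum of two smooth minimal hypersurfaces meeting transversely;}
\item[(c)] \emph{at a point of $\mathcal B$, $V$ has a multiplicity two tangent plane and is locally the graph of a two-valued $C^{1,1/4}$ function;}
\item[(d)] \emph{at a point of $\mathcal S$, no tangent cone is invariant under an $(n-1)$-dimensional space of translations.}
\end{enumerate}
\emph{The set $\mathcal B\cup\mathcal S$ is closed and has Hausdorff dimension at most $n-2$. If the metric is Euclidean, it is countably $(n-2)$-rectifiable.}

The bound $n-2$ is attained (Remark~\ref{branch}). We do not know whether $\mathcal S$ is always of smaller dimension, or whether the hypersurface in Theorem~A can be chosen without branch points. The rectifiability statement is a consequence of \cite{KW} and \cite{NV}.

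\subsection{The method} The energy is that of a system of immiscible fluids (\cite{AB}, \cite{Whi}) with infinitely many phases, in which many of the triangle inequalities between surface tensions are equalities. Two observations drive the proofs. First, a planar comparison excludes every junction other than a straight crossing of two sheets (Lemma~\ref{cones}). Second, the union of any one black cell and any one white cell is outward minimising (Lemma~\ref{outward}).

The second observation gives a comparison principle, and from it we obtain improvement of flatness in the manner of \cite{CC} and \cite{Sav}. The linearised problem at a double plane is that of harmonic maps into a tree (\cite{GS}), and the differential inequalities we find for it are those of \cite{CTV}. In Euclidean space, the conclusions of Section~\ref{graphs} could instead be obtained from Lemma~\ref{cones} and \cite{MW}; the direct proofs given here work in any smooth metric. To bound the branch set in such a metric we use Almgren's frequency function (\cite{Alm}, see also \cite{GL}). Following Almgren, we change the reference surface from one range of scales to the next, but we are able to use exact minimal graphs as references.

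\section{Coloured partition preliminaries}\label{prelim}

\subsection{Coloured partitions} Let $\mathcal L$ be a countable set of \emph{labels}, each of them black or white, with infinitely many of each colour. Define a metric on $\mathcal L$ by setting, for $\lambda\neq\mu$,
\[
d(\lambda,\mu)=\begin{cases}1&\text{if $\lambda,\mu$ have opposite colours,}\\2&\text{if $\lambda,\mu$ have the same colour.}\end{cases}
\]
Let $U$ be a Riemannian manifold of dimension $n+1$. A \emph{coloured partition} of $U$ is a measurable map $f:U\to\mathcal L$ whose \emph{cells} $[\lambda]=\{f=\lambda\}$ have locally finite total perimeter. We write $[\lambda\mu]=[\lambda]\cup[\mu]$, and we ignore sets of zero volume. Let $J_f$ be the union of the reduced boundaries of the cells. At $\Hh^n$-a.e.\ point of $J_f$ exactly two cells meet (\cite[Theorem 4.17]{AFP}); call their labels $f^+$ and $f^-$. Let $V_f$ be the integral varifold carried by $J_f$ with multiplicity $d(f^+,f^-)$, and set
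\[
\En(f;W)=\|V_f\|(W)=\int_{J_f\cap W}d(f^+,f^-)\,d\Hh^n .
\]
We call $f$ \emph{minimising} if $\En(f;W)\leq\En(f';W)$ whenever $\{f\neq f'\}\Subset W\Subset U$.

A colour-preserving map of labels does not increase $d$. Hence competitors may use extra labels not in $\mathcal L$, and we may assume that some labels of each colour are unused. To \emph{relabel} $f$ is to compose it with a colour-preserving injection.

\begin{lemma}\label{compact}
Let $U$ be connected and let $f_k$ be coloured partitions of $U$ with locally bounded energy. After passing to a subsequence and relabelling each $f_k$, they converge locally in measure to a coloured partition $f$. Under such convergence, $\En(f;W)\leq\liminf\En(f_k;W)$ for open $W$.
\end{lemma}

\begin{proof}
On a smooth connected domain compactly contained in $U$, number the cells of each colour by decreasing volume. By the relative isoperimetric inequality, the total volume of the cells beyond the $j$th tends to zero as $j\to\infty$, uniformly in $k$. So BV compactness gives convergence in measure (cf.\ \cite[Theorem 4.19]{AFP}). The limits obtained on nested domains agree up to relabelling, and a diagonal argument gives $f$. Lower semicontinuity holds because $\|V_f\|$ is the least upper bound of the total variation measures of the functions $d(\lambda,f)$, $\lambda\in\mathcal L$.
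\end{proof}

If $f$ is minimising, then comparison with its images under diffeomorphisms shows that $V_f$ is stationary and has non-negative second variation. Also $f$ is locally constant off $\spt\|V_f\|$.

\begin{lemma}\label{limits}
Let $f_k$ be minimising in $U$ for metrics $g_k\to g$ in $C^4_{\rm loc}$. After passing to a subsequence and relabelling, $f_k$ converges to a minimising $f$. Moreover $V_{f_k}\to V_f$, and the supports converge locally in Hausdorff distance.
\end{lemma}

\begin{proof}
Replacing $f_k$ by a constant in a ball bounds the energy locally, so Lemma~\ref{compact} applies. Let $\{f\neq f'\}\Subset W\Subset U$. By slicing, there is a smooth open set $W'$ with $\{f\neq f'\}\Subset W'\Subset W$, whose boundary carries no energy of $f$ or of any $f_k$, such that $\Hh^n(\partial W'\cap\{f_k\neq f\})\to0$ along a subsequence. Since $d\leq2$, replacing $f_k$ by $f'$ in $W'$ gives
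\[
\limsup\En(f_k;W')\leq\En(f';W').
\]
Together with lower semicontinuity, this proves that $f$ is minimising. Taking $f'=f$, it also shows that $\|V_{f_k}\|\to\|V_f\|$. The remaining claims follow from Allard's compactness theorem and the monotonicity formula (\cite{All}, \cite{Sim83}).
\end{proof}

\subsection{The linear theory} We use two known results. The first concerns harmonic maps into a star, that is, a countable union of rays with a common origin.

\begin{theorem}\label{star}
Let $v=(v_\scc)$ be a countable family of non-negative functions on a ball in $\R^n$, with $v_\scc v_\sd=0$ for $\scc\neq\sd$, such that each $v_\scc$ and $|v|=\sum v_\scc$ lie in $W^{1,2}_{\rm loc}$. Suppose that $v$ locally minimises $\sum\int|Dv_\scc|^2$ among such families. Then $v$ is locally Lipschitz, and at each zero $x_0$ of $|v|$ one of the following holds:
\begin{enumerate}
\item[(i)] near $x_0$ only two components $v_\scc,v_\sd$ are non-zero, and $v_\scc-v_\sd$ is harmonic with non-zero gradient;
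\item[(ii)] $|v(x)|=O(|x-x_0|^{3/2})$.
\end{enumerate}
Unless $v\equiv0$, the zeros of type {\rm(ii)} form a set of dimension at most $n-2$.
\end{theorem}

The Lipschitz bound is in \cite{KS}, and by \cite{Sun} only finitely many components are non-zero near any point. For finitely many components see \cite{GS} and \cite{CL}, and see \cite{ST} for the exponent $3/2$.

For two-valued functions we use the terminology of \cite{KW}. If $\varphi=\{\pm\varphi_1\}$ is symmetric and $C^1$, then $\mathcal K_\varphi$ is the set where both $\varphi$ and $D\varphi$ vanish.

\begin{theorem}[{\cite{SW16}, see also \cite[Section 2.2]{KW}}]\label{twoval}
Let $\varphi\not\equiv0$ be a symmetric two-valued function on $\R^n$, locally of class $C^{1,\alpha}$ and harmonic off $\mathcal K_\varphi$. Then $\dim\mathcal K_\varphi\leq n-2$ and $\rho^{3/2}[D\varphi]_{1/2,B_{\rho/2}}\leq C\sup_{B_\rho}|\varphi|$. If $\rho\int_{B_\rho}|D\varphi|^2/\int_{\partial B_\rho}|\varphi|^2$ is independent of $\rho$, then $\varphi$ is homogeneous.
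\end{theorem}

\section{Minimising cones with an $(n-1)$-dimensional axis}

\begin{lemma}\label{cones}
Let $f$ be minimising in $\R^{n+1}$. Suppose that $V_f$ is a non-zero cone invariant under translations along $\{0\}\times\R^{n-1}$. Then $V_f$ is a hyperplane of multiplicity $1$ or $2$, or the sum of two distinct hyperplanes. In the last case the four sectors have four different labels, of alternating colours.
\end{lemma}

\begin{proof}
$V_f$ is a finite sum of half-hyperplanes, and $f$ is constant on the sectors between them. The cross-section of $f$ is minimising in $\R^2$. Indeed, an improvement of the cross-section, applied over a cube of side $L$ in $\R^{n-1}$, would gain $cL^{n-1}$ at a cost of $CL^{n-2}$.

In the cross-section, regard each ray of multiplicity $2$ as two coincident rays bounding a sector of angle zero. Give this sector a label of the colour opposite to that of its neighbours. The colours now alternate, so the number of rays is even, say $2k$.

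Suppose that $k\geq3$. Then some three consecutive rays, with unit directions $e_1,e_2,e_3$, span an angle at most $2\pi/k\leq2\pi/3$. Let $\lambda_0,\dots,\lambda_3$ be the consecutive labels that they separate, and let $e$ be the unit bisector of $e_1$ and $e_3$. Then $e_i\cdot e\geq1/2$ for each $i$. Put $p=\epsilon e$. In the unit disc, replace the segments $[0,e_i]$ by $[p,e_i]$, and give the triangles $0pe_1$ and $0pe_3$ the labels $\lambda_0$ and $\lambda_3$. These two labels have opposite colours, so the new segment $[0,p]$ has multiplicity $1$. The energy changes by at most
\[
\epsilon+\sum_{i=1}^3(|e_i-p|-1)\leq-\epsilon/2+O(\epsilon^2),
\]
a contradiction.

Thus there are two or four rays. By stationarity their directions sum to zero, so they come in opposite pairs. Finally, suppose that two lines cross and two opposite sectors have the same label. Cutting a corner off one of the other sectors and giving it this label would reduce the energy.
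\end{proof}

\section{Outward minimising sets and their linearisation}

A set $E$ is \emph{outward minimising} in $U$ if $P(E;W)\leq P(E\cup D;W)$ whenever $D\Subset W\Subset U$, where $P$ denotes perimeter.

\begin{lemma}\label{outward}
If $f$ is minimising, $\sa$ is black and $\scc$ is white, then $[\sa\scc]$ is outward minimising. In particular, so is each cell.
\end{lemma}

\begin{proof}
Let $E=[\sa\scc]$. We may assume that $D$ has finite perimeter and is disjoint from $E$. For $\lambda\notin\{\sa,\scc\}$, put $\pi(\lambda)=\scc$ if $\lambda$ is black and $\pi(\lambda)=\sa$ if $\lambda$ is white. For $\lambda,\mu\notin\{\sa,\scc\}$ and $\xi\in\{\sa,\scc\}$ we have
\[
d(\pi\lambda,\pi\mu)\leq d(\lambda,\mu),\qquad d(\pi\lambda,\mu)\leq d(\lambda,\mu)+1,\qquad d(\pi\lambda,\xi)=d(\lambda,\xi)-1 .
\]
Let $f'=\pi\circ f$ on $D$ and $f'=f$ elsewhere. Apply the three relations inside $D$, on $\partial^*D\setminus\partial^*E$, and on $\partial^*D\cap\partial^*E$ respectively. This gives
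\[
0\leq\En(f';W)-\En(f;W)\leq P(E\cup D;W)-P(E;W).
\]
For the last statement, take one of the two labels to be unused.
\end{proof}

We now use coordinates $(x,t)\in\R^n\times\R$, and $B_r$ denotes a ball in $\R^n$. Metrics $g$ are assumed to satisfy $\Lambda^{-1}\leq g\leq\Lambda$ for a fixed $\Lambda$, on which constants may depend. We put $\kappa(g)=\sum_{j=1}^4\sup|D^jg|$. When a sequence of metrics converges to a constant metric, the word \emph{harmonic} and the symbol $\Delta$ refer to the metric induced by the limit on $\{t=0\}$.

\begin{lemma}\label{linear}
Let $\delta_k\to0$. Let $g_k$ be metrics on $B_1\times(-1,1)$ converging to a constant metric, with $\kappa(g_k)=o(\delta_k)$. Let $E_k\supset\{t>\delta_k\}$ be outward minimising for $g_k$. Suppose that the sets $\{(x,t):(x,\delta_kt)\in E_k\}$ converge locally in measure to $\{t>w(x)\}$, where $|w|\leq1$. Then $w$ has a subharmonic representative. If $\psi$ is continuous and exceeds this representative on a compact set $K\subset B_1$, then
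\begin{equation}\label{trap}
E_k\supset\{x\in K,\ t>\delta_k\psi(x)\}\quad\text{for large }k.
\end{equation}
\end{lemma}

\begin{proof}
Let $w^*(x)$ be the supremum of all subsequential limits of $t_k/\delta_k$, where $x_k\to x$ and $(x_k,t_k)$ lies in the essential support of the complement of $E_k$. Then $w^*$ is upper semicontinuous, $w\leq w^*\leq1$ a.e., and \eqref{trap} holds if $\psi>w^*$ on $K$. It remains to show that $w^*$ is subharmonic and that $w^*\leq w$ a.e.

Let $B=B_\rho(x_0)\Subset B_1$ and let $\psi$ be smooth on $\overline B$, with $\psi>w^*$ on $\partial B$. Fix a large $k$ and drop it from the notation. For $s\geq0$ the set
\[
S_s=\{x\in B,\ t>\delta(\psi(x)+s)\}\setminus E
\]
is compactly contained in $B\times(-1,1)$. Let $Y(s)=|S_s|/\delta$ and $m(s)=-Y'(s)$. For a.e.\ $s$, the reduced boundary of $S_s$ consists of a part of the graph of $\delta(\psi+s)$, whose area is at most $Cm(s)$, and a part $\Sigma_s$ of $\partial^*E$. Since $E$ is outward minimising, the area of $\Sigma_s$ is at most that of the first part.

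Let $\nu$ be the outer unit normal of $S_s$, and let $\nu_0$ be the upward unit normal field of the graphs of $\delta(\psi+s)$. The divergence theorem gives
\begin{equation}\label{calib}
\Hh^n(\Sigma_s)\leq Cm(s),\qquad\tfrac12\int_{\Sigma_s}|\nu-\nu_0|^2\leq-\int_{S_s}\dv\nu_0 .
\end{equation}
Here $\dv\nu_0=-\delta(c\Delta\psi+o(1))$ as $k\to\infty$, with a constant $c>0$. If $\Delta\psi<0$ on $\overline B$, then \eqref{calib} forces $|S_s|=0$, and so $w^*\leq\psi$ in $B$. Hence $w^*$ is subharmonic.

Now let $x_0$ be a Lebesgue point of $w$ and take $\psi=w(x_0)+3\rho^{-2}|x-x_0|^2$. The right side of the second inequality in \eqref{calib} is then at most $C\delta^2\rho^{-2}Y$. Let $\delta U(x)$ be the length of the vertical fibre of $S_s$ over $x$. Up to a null set, $\{U>0\}$ lies in the projection of $\Sigma_s$, so it has measure at most $Cm$. Computing in the coordinates $(x,t-\delta\psi)$, we find
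\[
|DU|(\R^n)\leq\frac C\delta\int_{\Sigma_s}|\nu-\nu_0|\leq C\rho^{-1}(Ym)^{1/2}.
\]
The Sobolev inequality gives $Y=\int U\leq Cm^{1/n}\rho^{-1}(Ym)^{1/2}$, that is,
\[
-Y'\geq c(\rho^2Y)^{n/(n+2)} .
\]
Therefore $Y(s)=0$ for $s\geq C(\rho^{-n}Y(0))^{2/(n+2)}$. As $k\to\infty$, $Y(0)$ tends to $\int_B(w-\psi)_+$, which is $o(\rho^n)$ as $\rho\to0$. So $w^*(x_0)\leq w(x_0)$.
\end{proof}

\section{Graphical representation near pairs of planes and double planes}\label{graphs}

In this section $f$ is minimising in a cylinder $B_1\times J$. The interval $J$ is always assumed to contain the $1$-neighbourhood of the ranges of the affine functions under consideration.

We use Allard's theorem in the following form. Suppose that $\ell$ is affine and that $f$ takes only two labels, of opposite colours, in the slab $\{|t-\ell|<2\delta\}$. Suppose that one of them fills $\{\delta<t-\ell<2\delta\}$ and the other fills $\{-2\delta<t-\ell<-\delta\}$. The part of $V_f$ in the slab is then stationary by itself. By comparison, its mass over a smaller ball exceeds the area of the graph of $\ell$ by at most $C\delta$. If $\kappa(g)\leq\delta$ and $\delta$ is small, it follows that this part is, in the interior, the graph of a smooth function $u$ with $\|u-\ell\|_{C^2}\leq C\delta$. We call this the \emph{one-sheet case}.

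\begin{proposition}\label{cross}
There are $\varepsilon,C>0$ with the following property. Let $\sa\neq\sbb$ be black and $\scc\neq\sd$ white. Let $\ell_1,\ell_2$ be affine with $|D\ell_i|\leq1$, and put $\theta=|D\ell_1-D\ell_2|$. Suppose that $0<\delta\leq\varepsilon\theta$, that $\kappa(g)\leq\varepsilon\delta$, and that over $B_1$
\begin{equation}\label{four}
\begin{aligned}
\{t>\ell_1+\delta\}&\subset[\sa\scc],&\qquad\{t<\ell_1-\delta\}&\subset[\sbb\sd],\\
\{t>\ell_2+\delta\}&\subset[\sa\sd],&\{t<\ell_2-\delta\}&\subset[\sbb\scc].
\end{aligned}
\end{equation}
Then over $B_{1/2}$, $V_f$ is the sum of two smooth minimal graphs, of functions $u_1,u_2$ with $Du_1\neq Du_2$ everywhere and $\|u_i-\ell_i\|_{C^{1,1/2}}\leq C\delta$.
\end{proposition}

\begin{proof}
Allow for the moment $|D\ell_i|\leq2$. We claim that there are fixed $\rho\in(0,1/2)$ and $C$ such that, if $\varepsilon$ is small, then \eqref{four} holds over $B_\rho$ with $\rho^{3/2}\delta$ in place of $\delta$, for affine functions $\ell_i'$ satisfying $\sup_{B_1}|\ell'_i-\ell_i|\leq C\delta$.

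Consider a sequence of examples with $\varepsilon_k\to0$, and shear the coordinates so that $\ell_1=0$. The strips $\{|\ell_1-\ell_2|\leq3\delta_k\}$ have width tending to zero. After passing to a subsequence, they accumulate at most on a hyperplane. Away from this hyperplane, \eqref{four} puts us in the one-sheet case near $\{t=0\}$. So, after stretching $t$ by $\delta_k^{-1}$, the sets $[\sa\scc]$ and $[\sbb\sd]$ subconverge in measure to $\{t>w\}$ and $\{t<w\}$ for the \emph{same} function $w$, with $|w|\leq1$.

By Lemma~\ref{outward}, we may apply Lemma~\ref{linear} to both sets, reversing $t$ for the second. Thus $w$ is harmonic in all of $B_1$. For a fixed small $\rho$, it differs from its linearisation at $0$ by less than $\rho^{3/2}$ on $\overline B_\rho$. Now \eqref{trap} gives the first line of the improved \eqref{four} for large $k$. The second line is obtained in the same way, and the claim follows.

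Iterate the claim about each $x\in B_{1/2}$. The slopes change by at most $C\delta\leq\theta/4$ in total, and $\kappa$ scales at least linearly, so the hypotheses persist. Thus \eqref{four} holds over every $B_r(x)$, $r\leq1/2$, with width $C\delta r^{3/2}$ and suitable affine functions. It follows that there are $C^{1,1/2}$ functions $u_1,u_2$, satisfying the stated bounds, with
\[
[\sa\scc]=\{t>u_1\},\quad[\sbb\sd]=\{t<u_1\},\quad[\sa\sd]=\{t>u_2\},\quad[\sbb\scc]=\{t<u_2\}.
\]
So $V_f$ is the sum of their graphs. Each $u_i$ solves the minimal surface equation of $g$ off the $C^1$ hypersurface $\{u_1=u_2\}$. Being $C^1$, it is a weak solution across this hypersurface, and hence is smooth.
\end{proof}

\begin{lemma}\label{dichotomy}
There are $\varepsilon,\rho_0,C>0$ with the following property. Let $\sa\neq\sbb$ be black and let $\ell$ be affine with $|D\ell|\leq1$. Suppose that $\delta\leq\varepsilon$, that $\kappa(g)\leq\varepsilon\delta$, and that over $B_1$
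\begin{equation}\label{flat}
\{t>\ell+\delta\}\subset[\sa],\qquad\{t<\ell-\delta\}\subset[\sbb].
\end{equation}
Then for some $\rho\in[\rho_0,1/2]$, one of the following holds.
\begin{enumerate}
\item[(i)] \eqref{flat} holds over $B_\rho$ with $\rho^{5/4}\delta$ in place of $\delta$, for an affine $\ell'$ with $\sup_{B_1}|\ell'-\ell|\leq C\delta$.
\item[(ii)] Over $B_\rho$, $V_f$ is the sum of two smooth minimal graphs, of functions $u_i$ with $\|u_i-\ell\|_{C^{1,1/2}(B_\rho)}\leq C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $f_k,g_k,\delta_k$ are counterexamples with $\varepsilon=\rho_0=1/k$ and $C=k$. After a shear we may assume that $\ell=0$ and that $g_k$ converges to a constant metric.

\emph{Step 1: the blow-up.} By Lemma~\ref{limits}, $V_{f_k}$ converges to the plane $\{t=0\}$ with multiplicity $2$. Use the field $\zeta(x)^2t\nabla t$ in the first variation formula. This shows that the $x$-components $\nu_x$ of the unit conormal satisfy $\int|\nu_x|^2\,d\|V_{f_k}\|\leq C\delta_k^2$ locally. Hence the stretched partitions $f_k(x,\delta_kt)$ have locally bounded Euclidean energy. By Lemma~\ref{compact} we may assume that they converge to a coloured partition $f_\infty$.

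The variation of $t\mapsto f_k(x,t)$, integrated over $x\in B_r$, tends to $2|B_r|$. Each fibre of $f_\infty$ runs from $\sbb$ to $\sa$, so it has variation at least $2$. By lower semicontinuity, a.e.\ fibre has variation exactly $2$. Such a fibre consists of $\sbb$, then at most one white label, then $\sa$.

Let $h(x)\pm|v|(x)$ be the two transition heights. For each white $\scc$, let $v_\scc(x)=|v|(x)$ if the middle label is $\scc$, and $v_\scc(x)=0$ otherwise. Put $\widehat v_\scc=2v_\scc-|v|$. For $f_\infty$ we then have
\[
[\sa\scc]=\{t>h-\widehat v_\scc\},\qquad[\sbb\scc]=\{t<h+\widehat v_\scc\}.
\]
Lemmas~\ref{outward} and~\ref{linear}, applied to these sets and to $[\sa]$ and $[\sbb]$, give
\begin{equation}\label{ineq}
|\Delta h|\leq-\Delta\widehat v_\scc\quad\text{for every }\scc,\qquad|\Delta h|\leq\Delta|v|
\end{equation}
as measures. In particular $-\widehat v_\scc$ and $|v|$ are bounded subharmonic functions, so they lie in $W^{1,2}_{\rm loc}$.

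\emph{Step 2: the blow-up is harmonic.} Let $\psi=(\psi_\scc)$ be a competitor for $v$ in a ball, as in Theorem~\ref{star}. Since $\widehat v_\scc=|v|$ on $\{v_\scc>\psi_\scc\}$, we have
\[
\int D\widehat v_\scc\cdot D(\psi_\scc-v_\scc)=\int D\widehat v_\scc\cdot D(\psi_\scc-v_\scc)_+-\int D|v|\cdot D(v_\scc-\psi_\scc)_+\geq0 .
\]
At a.e.\ point, $|D\widehat v_\scc|=|Dv|$ for every $\scc$, and at most one $D\psi_\scc$ is non-zero. Summing over $\scc$ therefore gives $\int|Dv|^2\leq\int|Dv||D\psi|$. So $v$ is minimising and Theorem~\ref{star} applies.

Near any point other than a zero of type (ii), some $\widehat v_\scc$ is harmonic, and so $h$ is harmonic there by \eqref{ineq}. Since $|v|$ is Lipschitz, $\Delta|v|$ gives no mass to sets of dimension less than $n-1$. Hence \eqref{ineq} shows that $h$ is harmonic in $B_1$. This is also clear if $v\equiv0$.

\emph{Step 3: conclusion.} There are three cases, and in each we use \eqref{trap}.

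If $0$ is a zero of type (ii), then for small $\rho$ both $h+|v|$ and $h-|v|$ differ from the linearisation of $h$ by less than $\rho^{5/4}$ on $\overline B_\rho$. So (i) holds for large $k$.

If $v_\scc(0)>0$ for some $\scc$, put $\tau=v_\scc(0)/4$ and $h^\pm=h(0)\pm v_\scc(0)$. Over a small ball and for large $k$, the stretched cells satisfy
\[
[\sa]\supset\{t>h^++\tau\},\quad[\sa\scc]\supset\{t>h^-+\tau\},\quad[\sbb\scc]\supset\{t<h^+-\tau\},\quad[\sbb]\supset\{t<h^--\tau\}.
\]
We are then in the one-sheet case near each of the heights $\delta_kh^\pm$, and (ii) holds.

If $0$ is a zero of type (i), let $e=v_\scc-v_\sd$, so that $\widehat v_\scc=e=-\widehat v_\sd$ near $0$. Let $\ell_1,\ell_2$ be the linearisations of $\delta_k(h-e)$ and $\delta_k(h+e)$ at $0$. Then \eqref{four} holds over $B_{2\rho}$ with width $C\rho^2\delta_k$, while $\theta=2\delta_k|De(0)|$. For small $\rho$ and large $k$, Proposition~\ref{cross} applies after rescaling and gives (ii).

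In each case we have a contradiction.
\end{proof}

\begin{proposition}\label{double}
There is $\varepsilon>0$ such that if \eqref{flat} holds with $\ell=0$, $\delta\leq\varepsilon$ and $\kappa(g)\leq\varepsilon\delta$, then over $B_{1/2}$, $V_f$ is the graph of a two-valued $C^{1,1/4}$ function.
\end{proposition}

\begin{proof}
For $x\in B_{1/2}$, iterate Lemma~\ref{dichotomy} about $x$ as long as (i) holds. Let $r(x)$ be the radius of the ball on which (ii) is obtained, with $r(x)=0$ if the iteration never stops. For every $r\in[r(x),1/2]$ with $r>0$, \eqref{flat} holds over $B_r(x)$ with width $C\delta r^{5/4}$, for an affine function $\ell_{x,r}$. Consequently $|D\ell_{x,r}-D\ell_{x,s}|\leq C\delta r^{1/4}$ for $r(x)\leq s\leq r$.

Let $u^+(x)$ and $u^-(x)$ be the greatest and least heights of $\spt\|V_f\|$ over $x$. If $r(x)=0$, then $u^+$ and $u^-$ are differentiable at $x$, with the same value and the same derivative $\lim_{r\to0}D\ell_{x,r}$. If $r(x)>0$, then $\{u^-,u^+\}$ consists of two smooth functions on $B_{r(x)}(x)$. Their gradients lie within $C\delta r(x)^{1/4}$ of $D\ell_{x,r(x)}$, and have $C^{1/4}$ seminorm at most $C\delta$.

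Now let $r=|x-y|$ be small. If $r<\max\{r(x),r(y)\}$, the last estimate compares the unordered pairs of $1$-jets at $x$ and $y$. Otherwise all four jets lie within $C\delta r^{1/4}$ of the jet of $\ell_{x,2r}$. So $u=\{u^-,u^+\}$ is $C^{1,1/4}$. Where $u^+=u^-$, the graph separates $\sa$ from $\sbb$ and has multiplicity $2$. Hence $V_f$ is the graph of $u$.
\end{proof}

\section{Frequency functions and the size of the branch set}

Let $\alpha=1/4$. Let $u=\{h\pm v\}$ be a two-valued $C^{1,\alpha}$ function, with average $h$, whose graph is stationary for a smooth metric. The area of a sheet is $\int F(x,u,Du)$, where $F(x,z,p)$ is smooth and $F_{pp}>0$. Put $\mathcal K'=\mathcal K_v\cap\spt v$. In the Euclidean case the following is proved in \cite{SW16} by a different method.

\begin{proposition}\label{size}
$\mathcal K'$ has Hausdorff dimension at most $n-2$, and is discrete if $n=2$.
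\end{proposition}

Off $\mathcal K_v$, $u$ splits locally into two smooth solutions. Subtracting their equations gives
\begin{equation}\label{veq}
\dv(\widetilde ADv+\widetilde Bv)=\widetilde B\cdot Dv+\widetilde qv .
\end{equation}
Here $\widetilde A,\widetilde B,\widetilde q$ are the averages over $s\in[-1,1]$ of $F_{pp},F_{pz},F_{zz}$ at $(x,h+sv,Dh+sDv)$. They are single-valued and of class $C^\alpha$.

\begin{lemma}[{cf.\ \cite[Lemma 3.2]{SW16}}]\label{schauder}
On small balls,
\[
\sup_{B_{r/2}}(|v|+r|Dv|)+r^{1+\alpha}[Dv]_{\alpha,B_{r/2}}\leq Cr^{-n/2}\|v\|_{L^2(B_r)} .
\]
\end{lemma}

\begin{proof}
By scaling, interpolation and the absorption lemma of \cite{Sim97}, it is enough to prove that for each $\tau>0$
\[
[Dv]_{\alpha,B_{1/2}}\leq\tau[Dv]_{\alpha,B_1}+C_\tau\|v\|_{C^1(B_1)}
\]
for $C^{1,\alpha}$ solutions of equations \eqref{veq} with fixed bounds on the coefficients. If this fails, there are solutions with $[Dv_k]_{\alpha,B_1}=1$ and $\|v_k\|_{C^1}\to0$, and points $x_k,y_k\in B_{1/2}$ at which the H\"older quotient of $Dv_k$ exceeds $\tau$. Then $s_k=|x_k-y_k|\to0$. Consider the functions $s_k^{-1-\alpha}v_k(x_k+s_k\,\cdot)$.

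If $\operatorname{dist}(x_k,\mathcal K_{v_k})/s_k$ is bounded along a subsequence, they subconverge in $C^1_{\rm loc}$ to a symmetric two-valued harmonic function $\varphi$ with $0<[D\varphi]_{\alpha,\R^n}<\infty$. This contradicts the estimate of Theorem~\ref{twoval} as $\rho\to\infty$. Otherwise, we choose single-valued branches on larger and larger balls and subtract their linearisations at $0$. The limit is an ordinary entire harmonic function with the same property, which is again impossible.
\end{proof}

Fix a point of $\mathcal K'$, which we take to be $0$. After a shear and a linear change of $x$, and after multiplying $F$ by a constant, we may assume that $h(0)=0$, $Dh(0)=0$ and $F_{pp}(0,0,0)=\mathrm{Id}$. Set
\[
H_v(r)=\int_{\partial B_r}v^2,\qquad D_v(r)=\int_{B_r}|Dv|^2,\qquad\Nn_v(r)=1+\frac{rD_v(r)}{H_v(r)} .
\]
Testing \eqref{veq} with $v$ on $\{v\neq0\}$ and using $\int_{B_r}v^2\leq C(rH_v+r^2D_v)$, we get, for small $r$,
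\begin{equation}\label{cacc}
D_v\leq C(H_vD_v')^{1/2}+CH_v .
\end{equation}
Since $0\in\spt v$, it follows that $H_v(r)>0$ for all small $r$. Fix the exponents
\[
\beta=\frac{2\alpha}{n+1+2\alpha},\qquad\gamma=\frac{\alpha\beta}{2(n+2\alpha)},\qquad\sigma=\frac\gamma4 .
\]

\begin{lemma}\label{stage}
There is $c=c(n)>0$ such that the following holds for all sufficiently small $R$. Put $m=H_v(R)$ and suppose that $\Nn_v(R)\leq m^{-\sigma}$. Let $R'$ be the largest radius below $R$ with $H_v(R')=m^{1+\sigma}$. Then for $R'\leq r\leq r'\leq R$,
\begin{equation}\label{stagecon}
\Nn_v(r)\leq(1+R^c)\Nn_v(r'),\qquad\log\frac{H_v(r')}{H_v(r)}\leq1+C(n)\,\Nn_v(R)\log\frac{r'}r .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a reference graph.} Rescale $B_R$ to unit size and use the implicit function theorem in $C^{1,\alpha}$. This gives a solution $\varphi$ of the minimal surface equation in $B_R$, with $\varphi=h$ on $\partial B_R$, such that
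\[
|D\varphi|\leq CR^\alpha,\qquad[D\varphi]_\alpha\leq C,\qquad|D^2\varphi(x)|\leq C(R-|x|)^{\alpha-1}.
\]
The last bound is the interior estimate. By stationarity under vertical variations, $h$ satisfies the weak equation of $\varphi$ up to errors $O(v^2+|Dv|^2)$ in $F_p$ and $F_z$. Testing the difference of the two equations with $h-\varphi$ gives
\begin{equation}\label{hphi}
\int_{B_R}|D(h-\varphi)|^2\leq C\int_{B_R}(v^2+|Dv|^2)^2 .
\end{equation}

Since $m\leq CR^{n+1+2\alpha}$, the mean of $|Dv|^2+R^{-2}v^2$ over $B_R$ is at most $Cm^{1-\sigma}R^{-n-1}\leq Cm^{\beta/2}$. Let $w=u-\varphi$, a two-valued function. Interpolation with the $C^{1,\alpha}$ bounds, together with \eqref{hphi}, gives
\[
|w|+|Dw|\leq\epsilon:=Cm^\gamma\quad\text{on }B_R .
\]
Returning to \eqref{hphi}, we find for $r\leq R$ that
\begin{equation}\label{close}
\int_{\partial B_r}(h-\varphi)^2+r\int_{B_r}|D(h-\varphi)|^2\leq CR\int_{B_R}|D(h-\varphi)|^2\leq Cm^{1+2\gamma-\sigma}.
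\end{equation}

\emph{Step 2: variational identities.} Let $G(x,z,p)$ be $F(x,\varphi+z,D\varphi+p)$ minus its first order Taylor polynomial in $(z,p)$. All integrands involving $w$ are summed over its two values. Since $\varphi$ is a solution, $\int G(x,w,Dw)$ differs from the area by a term which is unchanged by compactly supported variations. So $w$ is stationary for this functional under the variations $w\mapsto(1+s\zeta)w$ and under reparametrisations of $x$, both of which are induced by ambient deformations.

Let $A=F_{pp}(x,\varphi,D\varphi)$, $\nu=x/|x|$, $\mu=A\nu\cdot\nu$ and $\eta(r)=\epsilon+r(R-r)^{\alpha-1}$. Note that $r\leq\eta$. On $B_r$ we have $|A-\mathrm{Id}|+r|DA|\leq C\eta$ and
\begin{gather*}
G=\tfrac12Ap\cdot p+O(z^2+|z||p|+|p|^3),\qquad G_p=Ap+O(|z|+|p|^2),\\
G_z=O(|z|+|p|),\qquad r|G_x|\leq C\eta\,(z^2+|p|^2).
\end{gather*}
Define
\begin{gather*}
H=\int_{\partial B_r}\mu w^2,\qquad P=\int_{\partial B_r}\frac{(G_p\cdot\nu)^2}\mu,\qquad S=\int_{\partial B_r}|Dw|^2,\\
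I=\int_{\partial B_r}w\,G_p\cdot\nu=\int_{B_r}(G_p\cdot Dw+G_zw),\qquad\Nn=1+\frac{rI}H .
\end{gather*}
The two expressions for $I$ agree by the first kind of variation. Summed over the two values, $w^2=2v^2+2(h-\varphi)^2$, and the same holds for gradients. So \eqref{close} and the Poincar\'e inequality give, for $R'\leq r\leq R$,
\begin{equation}\label{compare}
H=2H_v\,(1+O(R^\alpha+m^\gamma)),\qquad\Nn=\Nn_v\,(1+O(R^\alpha+m^\gamma)).
\end{equation}
They also give $\int_{B_r}(|Dw|^2+r^{-2}w^2)\leq C\Nn H/r$.

Differentiating $H=\int_{B_r}\dv(w^2A\nu)$, we obtain
\begin{equation}\label{Hprime}
H'=\frac{n-1}rH+2I+O\Big(\frac{\eta H}r+\epsilon\sqrt{HS}\Big).
\end{equation}
The second kind of variation, with the field $X=Ax/\mu$, gives
\[
\int_{\partial B_r}\big(G\,X\cdot\nu-(G_p\cdot\nu)\,X\cdot Dw\big)=\int_{B_r}\big(G\dv X+G_x\cdot X-G_{p_i}D_jw\,D_iX^j\big).
\]
We have $X\cdot\nu=r$ on $\partial B_r$, and $DX=\mathrm{Id}+O(\eta)$ in $B_r$. Hence
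\begin{equation}\label{Iprime}
I'=\frac{n-2}rI+2P+O\Big(\frac{\eta\Nn H}{r^2}+\epsilon S+\sqrt{HS}\Big).
\end{equation}

Put $Z=r^2P/H-(\Nn-1)^2$, which is non-negative by the Cauchy--Schwarz inequality, and put $s=r\sqrt{S/H}$. Since $S\leq C(I'+H)$, \eqref{Iprime} implies $s^2\leq C(Z+\Nn^2+\eta\Nn)$. By \eqref{Hprime} and \eqref{Iprime},
\[
r\Nn'=2Z+O(\eta\Nn+\epsilon s^2+\epsilon s\Nn+rs).
\]
Therefore, for small $R$,
\begin{equation}\label{ode}
r\Nn'\geq Z-C(\eta\Nn+\epsilon\Nn^2),\qquad\Big|\frac{rH'}H-(n-3+2\Nn)\Big|\leq C(\eta+\epsilon\Nn+\epsilon Z).
\end{equation}

\emph{Step 3: integration.} Let $L=\log(1/m)$, and consider the range $\max\{R',mR\}\leq r\leq R$, whose logarithmic length is at most $L$. Over this range $\int\eta\,dr/r\leq C(\epsilon L+R^\alpha)$. As long as $\Nn\leq4m^{-\sigma}$, we also have $\int\epsilon\Nn\,dr/r\leq CLm^{\gamma-\sigma}$. Since $m\leq R$, both bounds are at most a fixed positive power of $R$.

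Integrate the first inequality of \eqref{ode} inwards from $R$. By continuity, $\Nn\leq4m^{-\sigma}$ on the whole range. With \eqref{compare}, we obtain the first estimate of \eqref{stagecon} there, and also $\int Z\,dr/r\leq Cm^{-\sigma}$. The second inequality of \eqref{ode} now gives
\[
\Big|\log\frac{H_v(r')}{H_v(r)}-\int_r^{r'}(n-3+2\Nn)\,\frac{d\rho}\rho\Big|\leq1 .
\]
This proves the second estimate of \eqref{stagecon} on the same range. Finally, $n-3+2\Nn\geq1/2$. If $R'<mR$, the last display would give $L/2-1\leq\sigma L$, which is false. So the range is all of $[R',R]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{size}]
There are arbitrarily small $R$ with $\Nn_v(R)\leq H_v(R)^{-\sigma}$. Otherwise $H_v\leq C(rD_v)^{1/(1-\sigma)}$ for all small $r$. Then \eqref{cacc} gives $(D_v^{\sigma/(1-\sigma)})'\geq1/(Cr)$, which is impossible.

Choose such a radius $R_0$, so small that $R_0^c\leq\sigma/2$, and put $R_{j+1}=R_j'$. By \eqref{stagecon}, the hypothesis of Lemma~\ref{stage} passes from $R_j$ to $R_{j+1}$. We have
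\[
\log\frac1{H_v(R_j)}=(1+\sigma)^j\log\frac1{H_v(R_0)},\qquad\Nn_v(R_j)\leq(1+\sigma/2)^j\Nn_v(R_0).
\]
The second estimate of \eqref{stagecon} then forces $\log(R_j/R_{j+1})\to\infty$. Hence $\sum R_j^c<\infty$, and the first estimate shows that $\Nn_v(r)$ has a finite limit as $r\to0$. Using the second estimate again, $H_v(2r)\leq CH_v(r)$ for all small $r$.

By this doubling bound and Lemma~\ref{schauder}, any sequence of $L^2$-normalised blow-ups of $v$ at $0$ subconverges in $C^1_{\rm loc}$ to a non-zero symmetric two-valued harmonic function $\varphi$. The rescalings of $\mathcal K'$ accumulate only on $\mathcal K_\varphi$.

Suppose that $\Hh^s(\mathcal K')>0$ for some $s>n-2$. Blow up at a point of positive upper $\Hh^s_\infty$-density, along scales that realise this density. Then $\Hh^s(\mathcal K_\varphi)>0$, contrary to Theorem~\ref{twoval}. Since $\Nn_v$ has a limit, every blow-up $\varphi$ is homogeneous. When $n=2$ this gives $\mathcal K_\varphi=\{0\}$, so each point of $\mathcal K'$ is isolated.
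\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~C of the Introduction]
By Lemma~\ref{limits}, every tangent cone of $V$ is the varifold of a minimising partition of $\R^{n+1}$. Define $\mathcal S$ by (d). It has dimension at most $n-2$ by Almgren's stratification (\cite{Alm}). At any other point, some tangent cone is one of those listed in Lemma~\ref{cones}.

If it is a multiplicity one plane, the point is in $\mathcal R$ by Allard's theorem. If it is a pair of planes, choose coordinates in which they are $\{t=\pm x_1\}$. Along the blow-up sequence, Allard's theorem applies away from the axis. Hence \eqref{four} eventually holds for any given $\delta$, after exchanging the colours if necessary. By Proposition~\ref{cross} the point is in $\mathcal T$.

If the cone is a multiplicity two plane, Proposition~\ref{double} applies. If $v$ vanishes near the point, then $V$ is twice a $C^{1,1/4}$ stationary graph, and the point is in $\mathcal R$. Otherwise we put the point in $\mathcal B$. Locally $\mathcal B$ lies over $\mathcal K'$, so $\dim\mathcal B\leq n-2$ by Proposition~\ref{size}.

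The set $\mathcal R\cup\mathcal T$ is relatively open. In the Euclidean case, $\mathcal S$ is countably $(n-2)$-rectifiable by \cite{NV}. So is $\mathcal B$, by \cite{KW}: the set where the two sheets of a stationary two-valued $C^{1,\alpha}$ graph are tangent is countably $(n-2)$-rectifiable, unless the sheets coincide.
\end{proof}

\begin{proof}[Proof of Theorem~A of the Introduction]
Let $\Gamma=\pi_1(N)$ act on the universal cover $\widetilde N$. Call a coloured partition $f$ of $\widetilde N$ \emph{admissible} if
\begin{enumerate}
\item[(1)] every element of $\Gamma$ maps each cell onto a cell of the same colour, and
\item[(2)] $f(\gamma y)\neq f(y)$ for a.e.\ $y$, whenever $\gamma\neq1$.
\end{enumerate}
For such $f$, the varifold $V_f$ descends to a varifold in $N$, and we minimise the mass of the latter. Admissible partitions exist: take the translates of a polyhedral fundamental domain, all coloured black.

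Conditions (1) and (2) involve only the colour of $f(y)$ and the relation $f(y)=f(y')$. They are therefore preserved by relabelling and by local convergence in measure. By Lemma~\ref{compact} there is a minimiser $f$. Let $V$ be its varifold in $N$ and let $M=\spt\|V\|$.

We check that $f$ is minimising in every ball $B$ whose translates are disjoint. The group $\Gamma$ acts freely on the labels of the non-null cells, preserving colours. After adding labels if necessary, extend this to a free, colour-preserving action on all labels. Given a competitor $f'$ in $B$, replace $f$ by $\gamma\circ f'\circ\gamma^{-1}$ in each $\gamma B$. The result is equivariant, and so it is admissible. Thus $\En(f;B)\leq\En(f';B)$, and Theorem~C applies. Isotopies of $N$ lift and preserve admissibility, so $V$ is stationary with non-negative second variation.

A loop in $N\setminus M$ lifts to a path from some $y$ to $\gamma y$ along which $f$ is constant. By (2), $\gamma=1$. This proves (b), and it shows that $M\neq\emptyset$.

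For (a), only the stability of the immersion remains. Along $\mathcal T$ the normals of the two sheets are linearly independent. Hence every compactly supported normal section is the normal part of an ambient vector field supported away from $\mathcal B\cup\mathcal S$. The sheets of multiplicity $2$ meet no other sheets and may be varied separately. So stability of the immersion follows from that of $V$.

Let $n=2$ and $y\in\mathcal S$. Apply Lemma~\ref{cones} at the non-zero points of a tangent cone at $y$. It shows that the link is a sum of great circles, that no three of them meet, and that a double circle meets no other circle. So the cone is a sum of distinct planes, no three of which share a line. By Allard's theorem and Proposition~\ref{cross}, in every sufficiently small dyadic annulus about $y$, $V$ is a sum of smooth annuli, each $C^1$-close to one plane of such a cone. These annuli fit together into finitely many embedded minimal punctured discs of density $1$ at $y$. By Allard's theorem each disc extends smoothly across $y$. In particular $y$ is isolated in $\mathcal B\cup\mathcal S$.

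Points of $\mathcal B$ are also isolated, by Proposition~\ref{size}. Near one of them, $M$ is a two-valued $C^1$ graph which is an unbranched double cover of a punctured disc. If this cover is trivial, we get two smooth discs. Otherwise it is conformally a punctured disc, and its conformal harmonic parametrisation extends across the puncture with a branch point of multiplicity $2$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~B of the Introduction]
Fix two black labels $\sa,\sbb$, and assign a different white label to each component of $\{\phi^-<\phi^+\}$. Let $\mathbf Y$ be the star with one ray for each white label. A point $(h,v)\in\R\times\mathbf Y$, with $v$ on the ray $\scc$, determines a \emph{column}: the function of $t$ equal to $\sbb$ below $h-|v|$, to $\sa$ above $h+|v|$, and to $\scc$ in between. The boundary data define a continuous map $\phi:\partial\Omega\to\R\times\mathbf Y$, with $h\pm|v|=\phi^\pm$.

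Let $\mathcal P$ consist of $\sa$, $\sbb$ and all white labels. Order it by $\sbb<\scc<\sa$ for every white $\scc$, and let $\operatorname{rk}=0,1,2$ be the rank. This is a lattice in which
\[
\operatorname{rk}(\lambda\vee\mu)+\operatorname{rk}(\lambda\wedge\mu)=\operatorname{rk}\lambda+\operatorname{rk}\mu,\qquad d(\lambda,\mu)=2\operatorname{rk}(\lambda\vee\mu)-\operatorname{rk}\lambda-\operatorname{rk}\mu .
\]
Since $(\lambda\wedge\lambda')\vee(\mu\wedge\mu')\leq(\lambda\vee\mu)\wedge(\lambda'\vee\mu')$, these identities show that $d$ is submodular (a known property of modular lattices, cf.\ \cite{Hir}). So $\mathcal P$-valued partitions satisfy
\begin{equation}\label{submod}
\En(f\wedge f';W)+\En(f\vee f';W)\leq\En(f;W)+\En(f';W).
\end{equation}

\emph{Step 1: a minimiser.} Suppose first that $\phi$ is Lipschitz and uses finitely many rays. Extend it to $\R^n\setminus\Omega$ by nearest point projection, and fix $T>\max|\phi^\pm|+1$. Consider the $\mathcal P$-valued partitions which are given by the columns of $\phi$ over $\R^n\setminus\Omega$, and which equal $\sa$ for $t>T$ and $\sbb$ for $t<-T$. By Lemma~\ref{compact}, some of these minimise the energy in a large ball. Among the minimisers, let $f$ maximise the integral of the rank. By \eqref{submod}, $f$ is the largest minimiser. Sending the other black labels to $\sa$ does not increase energy, so $f$ also minimises among all coloured partitions.

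By the proof of Lemma~\ref{outward}, the sets $[\sa],[\sbb],[\sa\scc],[\sbb\scc]$ are outward minimising for changes in $W=\overline\Omega\times[-T,T]$. Suppose that one of them contains the part of a half-space lying outside $W$ and near it. Then it also contains the part inside $W$, by \eqref{calib} with $\nu_0$ constant. Horizontal half-spaces show that the constraints at $t=\pm T$ are inactive.

By strict convexity, for any $p\in\partial\Omega$, a continuous function on $\partial\Omega$ has strict affine majorants and minorants with values at $p$ arbitrarily close to its own. Apply this to $h\pm|v|$ and $h\pm\widehat v_\scc$. We conclude that, for every $\tau>0$ and all $x$ near $p$, $f(x,\cdot)$ agrees with the column of $\phi(p)$ outside the $\tau$-neighbourhoods of $\phi^\pm(p)$.

\emph{Step 2: continuity.} Given a small $\tau>0$, let $f'(x,t)=f(x+e,t+\tau)$. By Step~1 and compactness of $\partial\Omega$, for all sufficiently small $e\in\R^n$ we have $f\leq f'$ outside $(\Omega\cap(\Omega-e))\times\R$. So $f\wedge f'$ competes with $f$, and $f\vee f'$ competes with $f'$. By \eqref{submod} both are minimisers, and the maximality of $f'$ gives $f\leq f'$.

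With $e=0$, this shows that $f$ is monotone in $t$. So $f$ is given by the columns of a map $\overline\Omega\to\R\times\mathbf Y$. With general $e$, it shows that this map is continuous; by Step~1 it equals $\phi$ on $\partial\Omega$. The same comparison shows that uniformly close boundary data give uniformly close maps.

A general $\phi$ is a uniform limit of Lipschitz maps that use finitely many rays. By Lemma~\ref{limits}, we therefore obtain a continuous extension of $\phi$ whose columns form a minimising partition $f$ of $\Omega\times\R$. Let $u^\pm$ be its transition heights. The white label is locally constant on $\{u^-<u^+\}$, so each component of this set contains at most one component of $\{\phi^-<\phi^+\}$. The varifold $V=V_f$ is the graph of $\{u^-,u^+\}$, and it is stationary and stable.

\emph{Step 3: a gradient bound.} We follow \cite{BDM}; for the use of capacity with two-valued graphs, cf.\ \cite{Hie}. By Theorem~C, $\mathcal B\cup\mathcal S$ is closed, and is covered by an $\Hh^{n-2}$-null set and countably many Lipschitz images of compact $(n-2)$-discs. Since $\|V\|$ gives mass at most $Cr^n$ to balls of radius $r$, each of these sets has zero $2$-capacity in $V$. Hence so does $\mathcal B\cup\mathcal S$. This justifies the integrations by parts below, which take place on the smooth immersed hypersurface $\Sigma$ lying over $\mathcal R\cup\mathcal T$.

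The unit normal $\nu$ pointing towards increasing rank is continuous on $\Sigma$, because the four labels at a crossing are distinct. The function $\omega=\nu\cdot\partial_t\geq0$ satisfies $\Delta_\Sigma\omega=-|A_\Sigma|^2\omega$. It is positive, since $\Sigma$ contains no vertical segment. For $0<\tau\leq1$, the bounded function $q=\log(2/(\omega+\tau))\geq0$ satisfies $\Delta_\Sigma q\geq|\nabla q|^2$. Hence, for $\zeta\in C_c^1(\Omega)$,
\[
\int_\Sigma\zeta^2|\nabla q|^2\leq4\int_\Sigma|\nabla\zeta|^2 .
\]
Test the equation $\Delta_\Sigma t=0$ with $t\zeta^2q$. Use $|\nabla t|^2=1-\omega^2$, $|\nabla t\cdot\nabla\zeta|\leq\omega|D\zeta|$ and $\omega q\leq1$. We find that $\int_\Sigma\zeta^2q$ is bounded independently of $\tau$. By the mean value inequality for subharmonic functions, $q$ is locally bounded independently of $\tau$. So $\omega$ is locally bounded below over $\Omega$. The functions $u^\pm$ are continuous, and the projection of $\mathcal B\cup\mathcal S$ is relatively closed and $\Hh^{n-1}$-null. Therefore $u^\pm$ are locally Lipschitz.

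\emph{Step 4: $\mathcal S$ is empty.} Any tangent cone of $V$ comes from a minimising partition and is a sum of at most two Lipschitz graphs. On its immersed part, $\omega$ is homogeneous of degree $0$ and bounded below. Test the equation
\[
-\Delta_\Sigma\log\omega=|A_\Sigma|^2+|\nabla\log\omega|^2
\]
with the square of a radial cut-off function. The left side contributes zero, so $A_\Sigma=0$. Each component of the immersed part is thus an open subset of a hyperplane, with relative boundary of dimension at most $n-2$. It is therefore dense in that hyperplane. So the cone is a sum of at most two hyperplanes, and $\mathcal S=\emptyset$.

By Theorem~C, $u$ is locally a two-valued $C^{1,1/4}$ function, and by \cite[Theorems 7.1 and 7.4]{SW16} it is locally $C^{1,1/2}$. This proves (a). If a component of $\{u^-<u^+\}$ did not meet $\partial\Omega$, then $u^-$ and $u^+$ would be distinct solutions on it with the same boundary values. This contradicts the maximum principle, and (b) follows.
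\end{proof}

\begin{rmk}\label{branch}
Let $\Omega$ be the unit disc in $\R^2$ and let $\phi^\pm(e^{i\vartheta})=\pm|\cos(3\vartheta/2)|$. The largest minimiser is invariant under rotation by $2\pi/3$, combined with a cyclic permutation of the three white labels. Suppose that $u$ had no branch point. Then $u=\{u_1,u_2\}$ for two distinct smooth solutions, and by (b), $u_1-u_2$ has exactly three nodal domains. Two of them share a regular nodal arc, and so by symmetry every two of them do. This is impossible, since adjacent nodal domains have opposite signs. So $u$ has a branch point. By slicing, the product of this partition with $\R^{n-2}$ is minimising. Hence the dimension bound in Theorem~C is sharp for every $n$.
\end{rmk}

\end{document}
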